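\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools,esint}
\usepackage[margin=1.15in]{geometry}
\let\div\relax
\DeclareMathOperator\div{div}
\DeclareMathOperator\dist{dist}
\DeclareMathOperator\sgn{sgn}
\DeclareMathOperator\re{Re}
\DeclareMathOperator\im{Im}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\T{\mathbb T}
\newcommand\PP{\mathbb P}
\newcommand\cL{\mathcal L}
\newcommand\cA{\mathcal A}
\newcommand\cE{\mathcal E}
\newcommand\eps{\varepsilon}
\newcommand\jb[1]{\langle #1\rangle}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\title[Unbounded energy condensation]{Unbounded energy condensation in the steadily forced 2D Navier--Stokes equations}
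\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We exhibit a time-independent, spatially periodic force with finitely many Fourier modes for which the energy per unit area of two-dimensional Navier--Stokes flow has no bound independent of the size of the domain. On a torus of size $L$, at fixed viscosity, uniformly bounded data generate solutions whose energy density reaches the order $L^2/\log^2L$ in the lowest Fourier mode and stays there forever. Up to the logarithm, this is the condensate predicted by Kraichnan's theory and the most that the energy inequality permits. On an infinite cylinder the same force produces velocity growth of order at least $t^{1/2}/\log^2t$. The large-scale flow is driven by the Reynolds stress of saturated Kelvin--Helmholtz waves, whose arrangement is stored in the initial data.
\end{abstract}

\maketitle

\section{Introduction}

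We study the forced Navier--Stokes system
\begin{equation}\label{nse}
\partial_tu-\Delta u+u\cdot\nabla u+\nabla p=f,\qquad \div u=0,\qquad u|_{t=0}=u^0
\end{equation}
on the torus $\T_L^2=(\R/2\pi L\Z)^2$, where $L$ is a large integer. The force $f$ is smooth, time-independent and $2\pi$-periodic, and both $f$ and $u$ have mean zero. Neither the force nor the viscosity depends on $L$.

Let $\cE(u)=\fint|u|^2$ be the energy density and put $c_f=\fint|(-\Delta)^{-1/2}f|^2$. The energy identity and Poincar\'e's inequality give $\frac d{dt}\cE+L^{-2}\cE\le c_f$, hence
\begin{equation}\label{upper}
\cE(u(t))\le e^{-t/L^2}\cE(u^0)+c_f\min(t,L^2).
\end{equation}
Kraichnan's theory \cite{Kr} predicts that this crude estimate has the right order. Energy injected at unit scale should move to larger scales and accumulate at a constant rate, until it forms a \emph{condensate} of energy density $\sim L^2$ in the lowest modes.

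For a steady force there is a strong effect in the opposite direction. A fast large-scale flow carries the fluid past the forcing pattern, which then does very little work on it. Simulations and asymptotic theory show that this sweeping can suppress the injection of energy and arrest the condensate \cite{TY,GY}. It is therefore a real question whether the problem is \emph{extensive}, in the sense that
\begin{equation}\label{E1}\tag{E1}
\limsup_{t\to\infty}\cE(u(t))\le C(f)
\end{equation}
for all solutions, with a constant independent of $L$. A companion question is whether there is a size-independent estimate in terms of the data, say
\begin{equation}\label{E2}\tag{E2}
\sup_{t\ge0}\cE(u(t))\le C(f,\|u^0\|_{C^j})
\end{equation}
for some $j$. As far as we know, it has remained open whether either estimate can fail for a steady periodic force, at any rate of divergence in $L$.

We prove that both fail, and that \eqref{upper} is sharp up to a logarithm. The force is of Kolmogorov type, that is, a shear. Points of the plane are written $(x,y)$.

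\begin{thm}\label{main}
There are a mean-zero $2\pi$-periodic trigonometric polynomial $F$ and positive constants $c$, $L_0$, $(C_j)_{j\ge0}$ with the following property. Let $f=F(y)e_1$. For every integer $L\ge L_0$ there is a divergence-free, mean-zero $u^0\in C^\infty(\T_L^2)$ with
\[
\|u^0\|_{C^j}\le C_j\qquad\text{for all }j\ge0,
\]
whose solution satisfies
\begin{equation}\label{mainbound}
\fint_{\T_L^2}u_1(x,y,t)\sin(y/L)\,dx\,dy\ \ge\ \frac{cL}{\log L}\big(1-e^{-t/L^2}\big)\qquad\text{for all }t\ge0.
\end{equation}
In particular $\cE(u(t))\ge\frac12c^2L^2/\log^2L$ for all $t\ge L^2$.
\end{thm}

At $t=L^2$ the energy density is at least of order $t/\log^2t$. Thus neither power in $\min(t,L^2)$ can be lowered in \eqref{upper}.

\begin{remark}
The force contains no information about the large scale. Its frequencies lie in a fixed finite subset of $\Z^2\setminus\{0\}$, and the mode in \eqref{mainbound} is fed only by the nonlinearity. The proof applies to a nonempty open set of smooth mean-zero periodic profiles $F$; see \eqref{Uchoice}.
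\end{remark}

\begin{remark}
The theorem has three limitations. We do not remove the logarithm, so we do not obtain an inverse energy flux bounded below uniformly in $L$. The proof does not cover a purely sinusoidal $F$. Finally, the data are specially chosen, and we make no claim about generic data.
\end{remark}

The construction also gives a single unbounded solution on the cylinder $\Omega=\T\times\R$, where $\T=\R/2\pi\Z$, and hence on the plane. Here ``solution'' means the unique global mild solution with bounded data \cite{GMS,AM}.

\begin{thm}\label{cylinder}
Let $f$ be the force of Theorem~\ref{main}. There is a divergence-free $u^0$ on $\Omega$, bounded together with all its derivatives, such that for some $c>0$ and all large $t$,
\[
\|u(t)\|_{L^\infty(\Omega)}\ge\frac{c\,t^{1/2}}{\log^2t}.
\]
\end{thm}

Without forcing, every bounded datum on the cylinder gives a solution that is bounded uniformly in time \cite{GS2}.

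Since \eqref{mainbound} holds for all time, it describes the permanent regime and not only a transient.

\begin{cor}\label{cor}
Let $f$, $c$, $L_0$ be as in Theorem~\ref{main}.
\begin{enumerate}
\item Estimates \eqref{E1} and \eqref{E2} are false. They remain false if their right-hand sides are multiplied by any function of $L$ that is $o(L^2/\log^2L)$.
\item For $L\ge L_0$, the global attractor $\mathfrak A_L$ of \eqref{nse} satisfies
\[
\frac{2c^2L^2}{\log^2L}\le\max_{u\in\mathfrak A_L}\cE(u)\le c_fL^2 .
\]
\item For $L\ge L_0$ there is an invariant probability measure under which $\cE\ge2c^2L^2/\log^2L$ almost surely, and the mean nonlinear energy transfer per unit area into the shell $|k|=1/L$ is at least $2c^2/\log^2L$.
\end{enumerate}
\end{cor}

\subsection{Inverse transfer and size-independent bounds}

The long-wave instability of Kolmogorov flow was found by Meshalkin and Sinai \cite{MS}. Its weakly nonlinear development, described by Sivashinsky \cite{Si}, leads to structures of increasing length but bounded velocity. Constantin, Foias and Manley \cite{CFM} and Tran and Shepherd \cite{TS} derived constraints that spectrally localized forcing imposes on any cascade. Tran, Shepherd and Cho \cite{TSC} studied the extensivity of the attractor dimension. None of these results bounds the energy from below as $L\to\infty$.

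For random forcing, Bedrossian, Coti Zelati, Punshon-Smith and Weber \cite{BCPW} deduce the flux laws of the dual cascade from an assumption of weak anomalous dissipation. Sznitman and Widmayer \cite{SW} prove a condensation bound in a finite-dimensional stochastic model. For unforced flow, Nguyen \cite{Ng} establishes a transient inverse transfer near a collapse of vortices.

Estimates independent of the size of the domain are closely tied to the theory of infinite-energy solutions; see the introduction of \cite{GS1}. Afendikov and Mielke \cite{AM} developed that theory on the cylinder. In the unforced case their bound is $\|u(t)\|_\infty\lesssim(1+t)^{1/2}$, which Gallay and Slijep\v cevi\'c improved first to $(1+t)^{1/6}$ and then to a constant \cite{GS1,GS2}. Theorem~\ref{cylinder} shows that no exponent below $\frac12$ is possible once a steady periodic force is allowed to vary along the axis.

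\subsection{Idea of the construction}

Let $U$ be the mean-zero periodic solution of $-U''=F$, so that $U(y)e_1$ is the laminar flow. Write
\[
u=(U(y)+V(y,t))e_1+w(x,y,t),
\]
where $w$ has zero mean in $x$. Then
\begin{equation}\label{mean}
\partial_tV=\partial_y^2V-\partial_y\sigma,\qquad\sigma=\fint w_1w_2\,dx .
\end{equation}
A stress $\sigma$ that varies by $s$ on the length scale $L$, and lasts for a time $L^2$, creates a mean flow of size $sL$. The device of placing oscillations in the data so that their averaged stress builds a prescribed low-frequency flow appears in the unforced constructions of Bourgain and Pavlovi\'c \cite{BP} and Palasek \cite{Pa}. There the oscillations decay on their own viscous time scale. We need them to last forever, and to survive the very fast flow that they create.

We take $U$ close to a square wave whose jumps, which we call \emph{layers}, are far apart and barely unstable. A layer can stay quiet, or it can carry a small saturated Kelvin--Helmholtz wave that draws its energy from the force. Such an \emph{active} layer produces a localized stress with nonzero integral. Because the force does not depend on $x$, it is invariant under Galilean boosts in the $x$ direction. Each wave therefore travels with the local mean flow and feels only its gradient, so sweeping has no effect. Activating layers in one part of the torus gives the required stress.

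Two points need care. First, the quiet layers are unstable. We keep them quiet by choosing the data with Wa\.zewski's retraction argument \cite{Wa}. Second, $\partial_yV$ is a parabolic singular integral of $\sigma$, so its maximum can exceed that of $\sigma$ by a factor $\log L$. We compensate by activating only one layer in every $\log L$, and this is the only source of the logarithm in the theorems. The reduction of each layer to one amplitude is the expansion of Stuart \cite{St}. Reductions of this kind for arrays of weakly interacting structures in parabolic systems were developed by Mielke and Zelik \cite{MZ}. Here the layers are also coupled at long range through \eqref{mean}.

\subsection{Notation}

We write $\jb y=(1+y^2)^{1/2}$, $a\odot b=\frac12(a\otimes b+b\otimes a)$ and $\nabla^\perp\psi=(\psi_y,-\psi_x)$. For a function $g$ on $\Omega$, its local norms are
\[
|g|_r(y)=\|g\|_{L^r(\T\times[y-1,y+1])}.
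\]
Let $H$ be the space of divergence-free fields in $L^2(\Omega)$ with zero mean in $x$, complexified when we discuss spectra, and let $\PP$ be the orthogonal projection onto $H$. Each $w\in H$ equals $\nabla^\perp\psi$ for a unique $\psi$ with zero mean in $x$, and $\|\psi\|_2\le\|w\|_2$. The one-dimensional heat kernel is $\Gamma_\tau$. Unless stated otherwise, constants in $\lesssim$ and $O(\cdot)$ are independent of time and of the parameters $\eps$, $N$, $\cA$ and $n$ introduced below.

Theorem~\ref{main} is proved in \S\ref{sec2}, and Theorem~\ref{cylinder} and Corollary~\ref{cor} in \S\ref{sec3}. The explicit computations for a single layer are in Appendix~\ref{app}.

\section{Proof of Theorem~\ref{main}}\label{sec2}

We work in units in which the waves have period $2\pi$ in $x$, and rescale at the end.

\subsection{Construction of the building block}

Let $R_*=4\sqrt3$ and $U_*=R_*\sgn y$. The linearization at $U_*e_1$ is the operator
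\[
\cL w=\Delta w-\PP\div(2U_*e_1\odot w)
\]
on $H$, defined by its form on $H\cap H^1$. It is a first-order perturbation of the Stokes operator, so it generates an analytic semigroup and its spectrum lies inside a parabola around the negative real axis.

\begin{lem}\label{layer}
The only point of the spectrum of $\cL$ in $\{\re\lambda>-1\}$ is $0$. It is a semisimple eigenvalue whose eigenspace is spanned by a field $\Phi=\nabla^\perp(\varphi(y)e^{ix})$ and its conjugate. There is a field $\Phi^*$, of frequency $-1$ in $x$, such that $\ell(w)=\int w\cdot\Phi^*$ satisfies $\ell\circ\cL=0$ and $\ell(\Phi)=1$. Moreover,
\[
|\Phi|+|\nabla\Phi|+|\Phi^*|+|\nabla\Phi^*|\lesssim e^{-|y|}.
\]
Define
\[
\sigma_0=\fint(2\re\Phi)_1(2\re\Phi)_2\,dx,\qquad V_0(y)=\int_0^y\sigma_0,\qquad\Psi=\cL^{-1}\PP\div(\Phi\otimes\Phi),
\]
with the inverse taken at frequency $2$ in $x$, and
\[
\kappa=\int2\sgn(y)\,e_1\odot\Phi:\nabla\Phi^*,\qquad a=-\int2\big(V_0e_1\odot\Phi+\bar\Phi\odot\Psi\big):\nabla\Phi^*.
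\]
Then
\[
\int_\R\sigma_0=-\frac1{\sqrt3},\qquad\kappa=\frac{\sqrt3}5,\qquad0.37<a<0.38.
\]
\end{lem}

The proof is in Appendix~\ref{app}. The critical value $4\sqrt3$ is due to Tatsumi and Gotoh \cite{TG} and Drazin \cite{Dr}. We put $A_*=(\kappa/a)^{1/2}\in(0,1)$. The spectral projection complementary to the kernel is denoted by $Q$. For real $w$ it is given by $Qw=w-2\re(\ell(w)\Phi)$.

\begin{lem}\label{semigroup}
There is $\beta\in(0,\frac12)$ such that for every tensor field $G$,
\[
\big|e^{\tau\cL}Q\PP\div G\big|_4(y)\lesssim\tau^{-3/4}e^{-\tau/2}\int_\R e^{-\beta|y-z|}|G|_2(z)\,dz .
\]
\end{lem}

\begin{proof}
For small $c_0>0$, all the nonzero spectrum of $\cL$ lies to the left of the contour $\mathcal C=\{\re\lambda=-\frac12-c_0|\im\lambda|\}$. Thus $e^{\tau\cL}Q=\frac1{2\pi i}\int_{\mathcal C}e^{\lambda\tau}(\lambda-\cL)^{-1}d\lambda$. Equip $H\cap H^1$ with the norm
\[
\|w\|_\lambda^2=\|\nabla w\|_2^2+(1+|\lambda|)\|w\|_2^2 .
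\]
As a map from this space to its dual, $\lambda-\cL$ has an inverse that is bounded uniformly on $\mathcal C$. For large $|\lambda|$ this follows by perturbation from the Stokes operator, and for the remaining $\lambda$ by compactness.

We now use the conjugation method of Combes and Thomas \cite{CT}. Let $\zeta(y)$ be bounded and smooth with $|\zeta'|,|\zeta''|\le2\beta$, and set $\mathcal T_\zeta\nabla^\perp\psi=\nabla^\perp(e^\zeta\psi)$. Let $\mathfrak b_\lambda$ be the form of $\lambda-\cL$. It is a local expression in the stream functions, so the Leibniz rule gives
\[
|\mathfrak b_\lambda(\mathcal T_{-\zeta}w,\mathcal T_\zeta g)-\mathfrak b_\lambda(w,g)|\lesssim\beta\|w\|_\lambda\|g\|_\lambda .
\]
For small $\beta$ the conjugated form is therefore uniformly invertible as well. Hence $w=(\lambda-\cL)^{-1}\PP\div G$ satisfies $\|\mathcal T_\zeta w\|_\lambda\lesssim\|e^\zeta G\|_2$. By Ladyzhenskaya's inequality,
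\[
\|e^\zeta w\|_4\lesssim(1+|\lambda|)^{-1/4}\|e^\zeta G\|_2 .
\]
Integration over $\mathcal C$ produces the factor $\tau^{-3/4}e^{-\tau/2}$. Finally, split $G$ into pieces supported in unit strips. For the piece at height $z$, take for $\zeta$ a smoothed and truncated version of $\beta|\cdot-z|$, and sum.
\end{proof}

The lemma extends $e^{\tau\cL}Q\PP\div$ to tensors that do not decay in $y$. Duhamel's formula remains valid for bounded solutions: cut off the stream function at $|y|\sim r$ and let $r\to\infty$. The exponential factor removes the errors caused by the cutoff.

\subsection{Construction of the full solution}

\subsubsection{The force and the data}

Let $\eps>0$ be a small absolute constant, to be fixed in the course of the proof, and set
\[
m=\lceil\eps^{-1/2}\rceil,\qquad P=\pi m,\qquad y_n=nP,\qquad R=R_*+\eps^2,\qquad\delta=|\log\eps|^{-1/2}.
\]
Let $U_\square=(-1)^nR$ on $(y_n,y_{n+1})$. Choose a mean-zero $2P$-periodic trigonometric polynomial $U$ with
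\begin{equation}\label{Uchoice}
\|U-U_\square\|_{L^4(0,2P)}<\eps^4 ,
\end{equation}
and take the force $-U''(y)e_1$.

\begin{define}\label{admissible}
Let $N\ge2$ be even and let $\cA\subset\Z$ be nonempty and $N$-periodic. For $r\ge1$ put $d(r)=r^{-1}\sup_s\#(\cA\cap[s,s+r))$. We call $\cA$ \emph{admissible} if
\begin{equation}\label{dini}
\int_1^Nd(r)\,\frac{dr}r\le C_* .
\end{equation}
Here $C_*\ge2$ is an absolute constant, fixed before $\eps$, and large enough for the sets used in \S\ref{sec3}.
\end{define}

Fix an admissible set $\cA$ of active layers. We measure the waves against the weights
\[
\rho_n=\eps^{\dist(n,\cA)},\qquad h(y)=\sum_{n\in\Z}\rho_ne^{-\gamma|y-y_n|},\qquad h_n(y)=h(y+y_n),\qquad\gamma=\beta/4 .
\]
Since $\rho_{n\pm1}\le\rho_n/\eps$ and $e^{-\gamma P/4}\ll\eps$, we have
\begin{equation}\label{h1}
h\lesssim1,\qquad h(z)\le e^{\gamma|y-z|}h(y),\qquad h_n(y)\lesssim\rho_ne^{-\gamma|y|/2}\quad\text{for }|y|\le P/2 .
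\end{equation}
In particular $h_n(y)\lesssim\rho_ne^{\gamma|y|}$ for every $y$. Using also $\rho_n^2\le\sum_{j\in\cA}2^{-|n-j|}$, we get, for each interval $I$,
\begin{equation}\label{h2}
\int_Ih^2\lesssim r\,d(r),\qquad r=\max(1,|I|/P).
\end{equation}

Let $(\mathcal Rw)(x,y)=(-w_1,w_2)(-x,y)$. This reflection turns a downward jump of the shear into an upward one. For an $N$-periodic complex sequence $\alpha$, we solve \eqref{nse} with the data
\begin{equation}\label{data}
V(0)=0,\qquad w(x,y,0)=\sum_{n\in\Z}\mathcal R^n\big[2\re(\alpha_n\Phi)\big](x,y-y_n).
\end{equation}
These data are Lipschitz and periodic, with periods $2\pi$ in $x$ and $NP$ in $y$. The solution is global and smooth for $t>0$. As an element of $H^1_{loc}$ it depends continuously on $(t,\alpha)$.

To study the $n$th layer we move with it. Put $\xi_n(t)=\int_0^tV(y_n,s)\,ds$ and
\begin{align*}
w^n&=\mathcal R^n\big[w(\cdot+\xi_n(t),\cdot+y_n,t)\big],&V^n&=(-1)^n\big(V(y+y_n,t)-V(y_n,t)\big),\\
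\sigma^n&=(-1)^n\sigma(y+y_n,t),&E^n&=(-1)^nU(y+y_n)-R\sgn y .
\end{align*}
Then $\sigma^n$ is the stress of $w^n$, and
\begin{equation}\label{frame}
\partial_tw^n=\cL w^n-\PP\div G^n,\qquad G^n=w^n\otimes w^n+2\big(\eps^2\sgn y+V^n+E^n\big)e_1\odot w^n .
\end{equation}
The possibly large velocity $V(y_n,t)$ has disappeared from this equation. The amplitude $A_n=\ell(w^n)$ is a $C^1$ function of $t\ge0$, and
\begin{equation}\label{Adot}
w^n=v^n+Qw^n,\qquad v^n\coloneqq2\re(A_n\Phi),\qquad\dot A_n=\int G^n:\nabla\Phi^* .
\end{equation}
We have $A_n(0)=\alpha_n+O(\sum_{j\ne n}|\alpha_j|e^{-|j-n|P/2})$. So the real-linear map $\alpha\mapsto A(0)$ is within $\frac12$ of the identity in the norm $\sup_n|\alpha_n|/\rho_n$. We may therefore use $A(0)$ to parametrize the data.

\subsubsection{The amplitude equations}

\begin{prop}\label{apriori}
Let $\eps$ be sufficiently small. Suppose that $|A_n(t)|\le2\eps\rho_n$ for all $n$ and all $t\in[0,T_0]$. Then on $[0,T_0]$,
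\begin{gather}
|w|_4\lesssim\eps h,\qquad|Qw^n|_4\lesssim\eps^2\jb y^2h_n,\label{wbounds}\\
\dot A_n=(\kappa\eps^2-a|A_n|^2)A_n+O\big(\eps^3\rho_n\delta_n(t)\big),\qquad\delta_n(t)\coloneqq\delta+\rho_n^2\jb t^{-1/2}.\label{landau}
\end{gather}
\end{prop}

\begin{proof}
There is an absolute constant $K_0$ such that $|w(0)|_4\le K_0\eps h$, and $|v^n(t)|_4\le K_0\eps h_n$ for $t\le T_0$. We work on a time interval $[0,t_1]\subset[0,T_0]$ on which
\begin{equation}\label{boot}
|w|_4\le(K_0+2)\eps h .
\end{equation}
Step 2 improves this bound, so by continuity and periodicity we may take $t_1=T_0$.

\emph{Step 1: a first bound for the mean flow.} By \eqref{mean},
\begin{equation}\label{Vformula}
V(t)=-\int_0^t\Gamma_\tau'*\sigma(t-\tau)\,d\tau ,
\end{equation}
and $|\sigma|_2\lesssim\eps^2h^2$ by \eqref{boot}. For $\tau\le1$ this gives $\|\Gamma'_\tau*\sigma\|_\infty\lesssim\eps^2\tau^{-3/4}$. For $\tau\ge1$ we have
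\[
\|\Gamma''_\tau*\sigma\|_\infty\lesssim\eps^2\tau^{-3/2}\sup_{|I|=\sqrt\tau}\int_Ih^2 .
\]
By \eqref{h2}, the right side is $O(\eps^2\tau^{-3/2})$ for $\tau\le P^2$, and $O(\eps^2(P\tau)^{-1}d(\sqrt\tau/P))$ for $P^2\le\tau\le(NP)^2$. For $\tau\ge(NP)^2$ we expand $\sigma$ in a Fourier series. Its coefficients are at most $\fint|\sigma|\lesssim\eps^2/P$, so this range contributes $O(\eps^2/P)$ to the time integral. Using \eqref{dini}, we conclude that
\begin{equation}\label{tail}
\int_T^t\|\Gamma''_\tau*\sigma(t-\tau)\|_\infty\,d\tau\lesssim\eps^2\big(T^{-1/2}+P^{-1}\big)\qquad\text{for }1\le T\le t .
\end{equation}
Subtract the values of \eqref{Vformula} at $y+y_n$ and at $y_n$, and use \eqref{tail} with $T=1$. This yields
\begin{equation}\label{Vcrude}
|V^n(y,t)|\lesssim\eps^2\jb y .
\end{equation}

\emph{Step 2: the stable part.} Let $\tilde w$ be the part of $w^n(0)$ that comes from the terms of \eqref{data} with index different from $n$. For negative times define $G^n=\nabla\tilde w-2U_*e_1\odot\tilde w$. Since
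\[
e^{t\cL}Qw^n(0)=e^{t\cL}Q\tilde w=-\int_t^\infty e^{\tau\cL}Q\cL\tilde w\,d\tau ,
\]
Duhamel's formula for \eqref{frame} becomes
\begin{equation}\label{duhamel}
Qw^n(t)=-\int_0^\infty e^{\tau\cL}Q\PP\div G^n(t-\tau)\,d\tau .
\end{equation}
Put $\Theta(y)=\eps^4+\mathbf 1_{|y|\ge3P/4}$. By \eqref{Uchoice}, $|E^n|_4\lesssim\Theta$. Together with \eqref{boot}, \eqref{Vcrude} and the decay of $\Phi$, this gives
\begin{equation}\label{Gbound}
\begin{aligned}
|G^n-w^n\otimes w^n|_2&\lesssim\eps\big(\eps^2\jb y+\Theta\big)h_n&&\text{for }t\ge0,\\
|G^n|_2&\lesssim\eps\Theta h_n&&\text{for }t<0 .
\end{aligned}
\end{equation}
Also $|w^n\otimes w^n|_2\lesssim\eps^2h_n$. Lemma~\ref{semigroup} and \eqref{h1} now imply
\[
|Qw^n|_4\lesssim\eps h_n\Big(\eps+\eps^2\jb y+e^{-\gamma(3P/4-|y|)_+}\Big).
\]
For $|y|\le P/2$ the bracket is $O(\eps)$, so $|w^n|_4\le(K_0+1)\eps h_n$ there. As $n$ is arbitrary, this improves \eqref{boot}. Since $P\sim\eps^{-1/2}$, the bracket is $O(\eps\jb y^2)$ for all $y$. This proves \eqref{wbounds}.

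\emph{Step 3: the second harmonic.} We have $\Theta\lesssim\eps^2\jb y^4$. Hence \eqref{wbounds} and \eqref{Gbound} give
\begin{equation}\label{Gfine}
|G^n-\mathbf 1_{t\ge0}\,v^n\otimes v^n|_2\lesssim\eps^3\jb y^4h_n .
\end{equation}
The tensor $v^n\otimes v^n$ contains only the frequencies $0$ and $\pm2$ in $x$, so it contributes nothing to \eqref{Adot}. It follows that
\begin{equation}\label{slow}
|\dot A_n|\lesssim\eps^3\rho_n .
\end{equation}
Next, $\PP\div(v^n\otimes v^n)=2\re\big(A_n^2\,\PP\div(\Phi\otimes\Phi)\big)$ and $\Psi=-\int_0^\infty e^{\tau\cL}Q\PP\div(\Phi\otimes\Phi)\,d\tau$. Insert \eqref{Gfine} into \eqref{duhamel}. By \eqref{slow}, we may replace $A_n(t-\tau)^2$ by $A_n(t)^2$ with an error $O(\eps^4\rho_n^2\tau)$. We then extend the integral of this term from $[0,t]$ to $[0,\infty)$. Using Lemma~\ref{semigroup} and $\rho_ne^{-\beta|y|}\le h_n$, we obtain
\begin{equation}\label{second}
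\big|Qw^n-2\re(A_n^2\Psi)\big|_4\lesssim\big(\eps^3+\eps^2\rho_ne^{-t/2}\big)\jb y^4h_n .
\end{equation}

\emph{Step 4: the mean flow to leading order.} By \eqref{wbounds},
\begin{equation}\label{stresslocal}
\big|\sigma^n-|A_n|^2\sigma_0\big|_2\lesssim\eps^3\jb y^2h_n^2 .
\end{equation}
Let $T=|\log\eps|$ and $T'=\min(t,T)$, and write
\[
V^n(y,t)=-\int_0^t\big[(\Gamma'_\tau*\sigma^n(t-\tau))(y)-(\Gamma'_\tau*\sigma^n(t-\tau))(0)\big]\,d\tau .
\]
By \eqref{tail}, the range $\tau\ge T'$ contributes $O(\eps^2\delta\jb y)$. In the range $\tau\le T'$, replace $\sigma^n(t-\tau)$ by $|A_n(t)|^2\sigma_0$. By \eqref{slow} and \eqref{stresslocal}, this changes the integral by $O(\eps^3T^2\jb y^2)$. Since $\Gamma''_\tau=\partial_\tau\Gamma_\tau$, what remains is exactly
\[
|A_n(t)|^2\int_0^y\big(\sigma_0-\Gamma_{T'}*\sigma_0\big).
\]
As $\|\Gamma_{T'}*\sigma_0\|_\infty\lesssim\jb{T'}^{-1/2}$, we have shown that
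\begin{equation}\label{Vfine}
\big|V^n-|A_n|^2V_0\big|\lesssim\eps^2\delta_n(t)\jb y^2 .
\end{equation}

\emph{Step 5: conclusion.} Expand $G^n$ in \eqref{Adot}. By the definitions of $\kappa$ and $a$, the terms
\[
v^n\otimes v^n+2v^n\odot2\re(A_n^2\Psi)+2\big(\eps^2\sgn y+|A_n|^2V_0\big)e_1\odot v^n
\]
contribute exactly $(\kappa\eps^2-a|A_n|^2)A_n$. The other terms are integrated against $|\nabla\Phi^*|\lesssim e^{-|y|}$, and $h_n\lesssim\rho_ne^{\gamma|y|}$. The error in \eqref{second}, multiplied by $v^n$, contributes $O(\eps^4\rho_n+\eps^3\rho_n^3e^{-t/2})$. The error in \eqref{Vfine}, multiplied by $v^n$, contributes $O(\eps^3\rho_n\delta_n)$. The remaining terms are $Qw^n\otimes Qw^n$, $2(\eps^2\sgn y+V^n)e_1\odot Qw^n$ and $2E^ne_1\odot w^n$, and each contributes $O(\eps^4\rho_n)$. This proves \eqref{landau}.
\end{proof}

\subsubsection{Selection of the data}

\begin{prop}\label{selection}
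Let $\eps$ be sufficiently small. For every admissible $\cA$ there are data \eqref{data} with $\sup_n|\alpha_n|\lesssim\eps$ for which \eqref{wbounds} holds for all $t\ge0$ and the stress has the following property. If $g$ and $\hat g>0$ are functions of $y$ with
\[
|g|+P|g'|\le\hat g,\qquad\hat g(z)\le e^{|y-z|/(2P)}\hat g(y),
\]
then for all $t\ge0$,
\begin{equation}\label{stress}
\int\sigma(y,t)g(y)\,dy=-\frac{A_*^2\eps^2}{\sqrt3}\sum_{n\in\cA}(-1)^ng(y_n)+O\Big(\delta\eps^2\sum_{n\in\cA}\hat g(y_n)\Big).
\end{equation}
The integral and the sums extend over the whole line if $\hat g$ is integrable, and over one period if $g$ and $\hat g$ are $NP$-periodic.
\end{prop}

\begin{proof}
Set $A_n(0)=A_*\eps$ for $n\in\cA$. Let the other initial amplitudes range over the finite product of closed discs
\[
D=\prod_{0\le n<N,\ n\notin\cA}\{|A_n(0)|\le\eps\rho_n\}.
\]
For a point of $D$, let $T_0\in[0,\infty]$ be the first time at which $|A_n|=\eps\rho_n$ for some $n\notin\cA$.

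For $n\in\cA$ put $r_n=|A_n|/\eps$. As long as $t\le T_0$ and all the $r_n$ lie in $(0,2]$, Proposition~\ref{apriori} gives
\[
\dot r_n=\eps^2\Big(a(A_*^2-r_n^2)r_n+O\big(\delta+\jb t^{-1/2}\big)\Big).
\]
Up to time $1/\eps$, $r_n$ moves by $O(\eps)$. After that the error term is $O(\delta)$, and $A_*$ is a nondegenerate attracting zero of the main term. Hence
\begin{equation}\label{active}
|A_n(t)|=\big(A_*+O(\delta)\big)\eps\qquad\text{for }n\in\cA,\ t\le T_0 .
\end{equation}
In particular Proposition~\ref{apriori} applies up to time $T_0$.

If $n\notin\cA$, then $\rho_n\le\eps$ and $\delta_n\le2\delta$. So if $T_0<\infty$ and $|A_n(T_0)|=\eps\rho_n$, then
\[
\frac d{dt}|A_n|\Big|_{t=T_0}\ge\eps^3\rho_n\big(\kappa-a\eps^2-O(\delta)\big)>0 .
\]
Every exit is thus transversal. By continuous dependence on the data, $T_0$ is continuous on the subset of $D$ where it is finite. It vanishes on $\partial D$. If $T_0$ were finite everywhere, the map $(A_n(0))_{n\notin\cA}\mapsto(A_n(T_0))_{n\notin\cA}$ would be a retraction of $D$ onto $\partial D$, which is impossible. We choose a point with $T_0=\infty$. (If $\cA=\Z$ there is nothing to choose.)

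It remains to prove \eqref{stress}. Let $J_n=[y_n-P/2,y_n+P/2]$. We claim that
\[
\int_{J_n}\big|\sigma(y,t)-\mathbf 1_{n\in\cA}(-1)^nA_*^2\eps^2\sigma_0(y-y_n)\big|\,dy\lesssim\delta\eps^22^{-\dist(n,\cA)} .
\]
For $n\in\cA$ this follows from \eqref{stresslocal}, \eqref{active} and \eqref{h1}. For $n\notin\cA$ the left side is $O(\eps^2\rho_n^2)$ by \eqref{wbounds} and \eqref{h1}. Since $e^{1/2}<2$, we have
\[
\sum_n2^{-\dist(n,\cA)}\sup_{J_n}\hat g\lesssim\sum_{n\in\cA}\hat g(y_n).
\]
Finally, Lemma~\ref{layer} gives $\int_{J_n}\sigma_0(y-y_n)g(y)\,dy=-g(y_n)/\sqrt3+O(\hat g(y_n)/P)$, and $1/P\le\delta$.
\end{proof}

\subsection{Final estimates}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $L$ be large, and put $N=2L$, $M=\lceil\log N\rceil$ and $k=2\pi/(NP)=1/(mL)$. Take
\[
\cA=\{n:\ 0\le n\le N/6,\ n\equiv1\bmod 2M\}+N\Z .
\]
The elements of $\cA$ are at least $M$ apart. Hence $d(r)\le1/r+1/M$, the integral in \eqref{dini} is at most $2$, and $\cA$ is admissible. One period contains at least $N/(13M)$ elements of $\cA$. Each of them is odd and satisfies $\cos(ky_n)\ge\frac12$.

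Apply Proposition~\ref{selection} with $g=\cos ky$ and $\hat g=2$. For small $\eps$ the main term in \eqref{stress} dominates, and
\[
\fint\sigma(y,t)\cos ky\,dy\gtrsim\frac{\eps^2}{MP}\qquad\text{for all }t\ge0 .
\]
By \eqref{mean}, the coefficient $B(t)=\fint V\sin ky\,dy$ satisfies $B(0)=0$ and
\[
\dot B=-k^2B+k\fint\sigma\cos ky\,dy .
\]
Therefore
\begin{equation}\label{B}
B(t)\gtrsim\frac{\eps^2}{kMP}\big(1-e^{-k^2t}\big)\gtrsim\frac{\eps^2L}{\log L}\big(1-e^{-k^2t}\big).
\end{equation}
Since $L\ge2$, the profile $U$ is orthogonal to $\sin ky$, so $B=\fint u_1\sin ky$.

Now fix $\eps$, and with it $m$ and $U$. None of them depends on $L$. The data \eqref{data} are bounded in $L^\infty$ uniformly in $L$. By the standard local theory for bounded data, there is a time $t_0>0$, independent of $L$, at which every $C^j$ norm of $u(t_0)$ is bounded uniformly in $L$. The field
\[
m\,u(mx,my,t_0+m^2t)
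\]
has mean zero and solves \eqref{nse} on $\T_L^2$ with $F(y)=-m^3U''(my)$, which is a $2\pi$-periodic trigonometric polynomial. For this solution, \eqref{B} gives \eqref{mainbound}. The last assertion of the theorem follows from Bessel's inequality, $\cE(u)\ge2(\fint u_1\sin(y/L))^2$.
\end{proof}

\section{Proofs of Theorem~\ref{cylinder} and Corollary~\ref{cor}}\label{sec3}

\begin{proof}[Proof of Theorem~\ref{cylinder}]
We use the units of \S\ref{sec2}. Let
\[
\cA_\infty=\{2\lceil j\log^2j\rceil:\ j\ge2\},\qquad\cA_N=(\cA_\infty\cap[0,N/2])+N\Z ,
\]
where $N$ is large and even. An interval of length $r\ge1$ contains $O(r/\log^2(r+2))$ points of $\cA_\infty$. So each $\cA_N$ satisfies \eqref{dini} with an absolute constant, and this determines $C_*$. Let $u^N$ be the solution given by Proposition~\ref{selection}, with mean flow correction $V^N$ and stress $\sigma^N$. Since $\Gamma'_\tau$ is odd, \eqref{Vformula} reads
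\[
V^N(0,t)=\int_0^t\int_\R\Gamma'_\tau(y)\,\sigma^N(y,t-\tau)\,dy\,d\tau .
\]

Put $s=\sqrt\tau/P$. For $s\ge2$ we may use \eqref{stress} with $g=\Gamma'_\tau$ and $\hat g=C\tau^{-1}e^{-|y|/\sqrt\tau}$. As $N\to\infty$, the sums in \eqref{stress} converge to the corresponding sums over $\cA_\infty$, locally uniformly in $\tau$. Every $n\in\cA_\infty$ is even and positive, so $-(-1)^n\Gamma'_\tau(y_n)>0$. For $s$ above an absolute constant $s_0$, the interval $[s,2s]$ contains $\gtrsim s/\log^2s$ points of $\cA_\infty$. Thus
\[
\sum_{n\in\cA_\infty}|\Gamma'_\tau(y_n)|\gtrsim\frac s{\tau\log^2s},\qquad\sum_{n\in\cA_\infty}\hat g(y_n)\lesssim\frac s{\tau\log^2s}.
\]
These constants are absolute, so we may assume that $\eps$ was fixed small enough for the main term of \eqref{stress} to dominate. The range $\tau\le(s_0P)^2$ contributes a bounded amount to $V^N(0,t)$. Integrating in $\tau$, we find $c,C>0$, depending on $\eps$, such that for large $t$
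\begin{equation}\label{cyl}
\liminf_{N\to\infty}V^N(0,t)\ge\frac{c\,t^{1/2}}{\log^2t}-C .
\end{equation}

As before, $u^N(t_0)$ is bounded in every $C^j$ uniformly in $N$. On each interval $[t_0,T]$, the maximum principle bounds the vorticity uniformly in $N$. This bounds the part of $u^N$ with zero mean in $x$, and then \eqref{Vformula} bounds $V^N$. Parabolic regularity bounds all derivatives. A subsequence therefore converges in $C^\infty_{loc}(\Omega\times[t_0,\infty))$ to a mild solution $u$ whose value at $t_0$ is bounded with all derivatives. By \eqref{cyl}, the mean of $u_1$ over the circle $\{y=0\}$ is at least $c\,t^{1/2}/\log^2t-C+U(0)$. The rescaling used for Theorem~\ref{main} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Part (1) is immediate from Theorem~\ref{main}.

The $\omega$-limit set of the solution in Theorem~\ref{main} is nonempty, compact and invariant, so it is contained in $\mathfrak A_L$. By \eqref{mainbound}, each of its elements has energy density at least $2c^2L^2/\log^2L$ in the shell $|k|=1/L$. This gives the lower bound in (2), and \eqref{upper} gives the upper bound.

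By the Krylov--Bogoliubov theorem, the $\omega$-limit set carries an invariant probability measure. The force has no component in the shell $|k|=1/L$. Under this measure, the mean nonlinear transfer into the shell therefore equals the mean dissipation there, which is $L^{-2}$ times its mean energy density. This proves (3).
\end{proof}

\appendix

\section{The spectrum and the coefficients of a single layer}\label{app}

This appendix proves Lemma~\ref{layer}. Throughout, $D=d/dy$, and $[\,\cdot\,]$ denotes the jump at $y=0$.

\subsection{The spectrum}

The form of $\lambda-\cL$ is
\[
\int\big(\nabla w:\nabla\bar g+\lambda w\cdot\bar g+U_*\partial_xw\cdot\bar g\big)+2R_*\int_{y=0}w_2\bar g_1\,dx .
\]
For $\re\lambda>-1$ the first integral is coercive, by Poincar\'e's inequality in $x$, and the second is compact. So the spectrum in this half-plane consists of isolated eigenvalues of finite multiplicity.

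Consider the shear $R\sgn y$ with a general $R>0$, and a stream function $\varphi(y)e^{ikx}$ with $\varphi\in H^2(\R)$. Put $\omega=(D^2-k^2)\varphi$. The weak form of the eigenvalue problem is equivalent to
\begin{equation}\label{OS}
\begin{gathered}
(D^2-k^2-\lambda\mp ikR)\,\omega=0\quad\text{for }\pm y>0,\\
[\omega]=-2ikR\varphi(0),\qquad[\omega']=2ikR\varphi'(0).
\end{gathered}
\end{equation}
Take $k=1$ first. Let $q_\pm=(1+\lambda\pm iR)^{1/2}$, with positive real parts. The decaying solutions on $\pm y>0$ are
\[
\varphi=\varphi(0)e^{-|y|}+c_\pm\frac{e^{-q_\pm|y|}-e^{-|y|}}{q_\pm-1},\qquad\omega=c_\pm(q_\pm+1)e^{-q_\pm|y|},
\]
with the obvious limit when $q_\pm=1$. Continuity of $\varphi'$ means $2\varphi(0)+c_++c_-=0$. Given this, the jump conditions reduce to $(q_\pm+1)c_\pm=(\lambda\mp iR)\varphi(0)$. Hence a nonzero solution is unique up to a factor, and it exists precisely when
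\[
2+\frac{q_-^2-1}{q_++1}+\frac{q_+^2-1}{q_-+1}=0 .
\]
With $S=q_++q_-$ this reads $S^2+S+1=3q_+q_-$. Since $q_+-q_-=2iR/S$, we have $q_+q_-=S^2/4+R^2/S^2$, and the equation becomes $S^2(S+2)^2=12R^2$. Its only root with $\re S>0$, and the corresponding eigenvalue, are
\[
S=\big(1+2\sqrt3R\big)^{1/2}-1,\qquad\lambda=\frac{(S-4)(S+2)}6 .
\]
For general $k\ne0$, scaling and conjugation replace $R$ by $R/|k|$ and $\lambda$ by $\lambda/k^2$.

From now on $R=R_*=4\sqrt3$. For $|k|=1$ we get $S=4$ and $\lambda=0$. For $|k|\ge2$ we get $0<S\le\sqrt{13}-1$, which would force $\lambda\le-k^2$. So $0$ is the only eigenvalue in $\{\re\lambda>-1\}$.

Put
\[
q=2+\sqrt3i,\qquad\theta=q-1,\qquad\mu=q+1,
\]
so that $q^2=1+iR$. The functions $\varphi,\omega,\chi,\varphi_2,\omega_2$ below all satisfy $g(-y)=\overline{g(y)}$, and we give them for $y>0$. The eigenfunction is
\[
\varphi=2e^{-y}-e^{-qy},\qquad\omega=-iRe^{-qy}.
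\]
The transposed problem has the same equation for $y\ne0$, with the conditions $\chi\in C^2$ and $[\chi''']=4iR\chi'(0)$. It is solved by
\[
\chi=i\eta,\qquad\eta=e^{-qy}-\theta e^{-y}.
\]
We compute
\[
\int_\R\chi\omega=2R\re\Big(\frac1{2q}-\frac\theta\mu\Big)=-\frac{5R}7\ne0 .
\]
Thus $0$ is semisimple, and we take for $\Phi^*$ the normalized multiple of $\nabla^\perp(\chi e^{-ix})$. The decay of $\Phi$ and $\Phi^*$ is visible from the formulas.

\subsection{The stress and the growth rate}

The stress is even, and for $y>0$
\[
\sigma_0=-2\im(\varphi'\bar\varphi)=-4\im(\theta e^{-\mu y})+2\sqrt3e^{-4y}.
\]
Since $\im(\theta/\mu)=\sqrt3/6$, we get $\int_\R\sigma_0=-1/\sqrt3$.

We compute $\kappa$ and $a$ in the equation for $\Delta\psi$, whose nonlinear term is $\psi_y\Delta\psi_x-\psi_x\Delta\psi_y$. A contribution $\mathcal N(y)e^{ix}$ to this term adds
\[
-\frac{\int\chi\mathcal N}{\int\chi\omega}=\frac7{5R}\int\chi\mathcal N
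\]
to the time derivative of the amplitude. An additional odd shear $W(y)e_1$ acting on $\Phi$ gives $\mathcal N=i(W\omega-W''\varphi)$, for which
\begin{equation}\label{shear}
\int\chi\mathcal N=i\int\big(W\omega\chi+W'(\varphi\chi)'\big).
\end{equation}
For $W=\sgn y$ this equals $-2\re\big(\int_0^\infty\omega\eta+(\varphi\eta)'(0)\big)=-2(-\frac{20}7+2)=\frac{12}7$. Hence $\kappa=\sqrt3/5$, in agreement with the value of $d\lambda/dR$ given by the dispersion relation.

\subsection{The Landau coefficient}

Write $\Psi=\nabla^\perp(\varphi_2e^{2ix})$ and $\omega_2=(D^2-4)\varphi_2$. The function $\varphi_2$ solves \eqref{OS} with $k=2$, $\lambda=0$ and the source $i(\varphi'\omega-\varphi\omega')$. This source equals $2R\theta e^{-\mu y}$ for $y>0$ and has a point mass $-2R$ at the origin. With $q_2=(4+2iR)^{1/2}\approx3.03498+2.28278i$, we therefore have
\[
\varphi_2=c_1e^{-\mu y}+c_2e^{-2y}+c_3e^{-q_2y},\qquad\omega_2=(-2\sqrt3+6i)e^{-\mu y}+2iRc_3e^{-q_2y},
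\]
where $c_1=(2\sqrt3+3i)/7$. By the symmetry in $y$, the matching conditions are the following four real equations at $y=0+$:
\[
\im\varphi_2=0,\qquad\re\varphi_2'=0,\qquad\im\omega_2=-2R\varphi_2,\qquad\re\omega_2'=-2R\im\varphi_2'-R .
\]
Their solution is
\begin{gather*}
c_2=2X-\frac{\sqrt3}{28}-\frac i{14},\qquad c_3=-X-\frac{\sqrt3}4-\frac{5i}{14},\\
X=\varphi_2(0)=\frac{7\sqrt3\re q_2-10\im q_2-10\sqrt3}{28(4-\re q_2)}\approx-0.12402 .
\end{gather*}
The interaction of $\bar\Phi$ with $\Psi$ gives $\mathcal N=i(2\bar\varphi'\omega_2+\bar\varphi\omega_2'-\varphi_2'\bar\omega-2\varphi_2\bar\omega')$. Integrating by parts and adding \eqref{shear} with $W=V_0$, we find
\[
a=\frac{14}{5R}\re(I_1+I_2+I_3),
\]
where
\[
I_1=\int_0^\infty\!\big(V_0\omega\eta+\sigma_0(\varphi\eta)'\big),\quad I_2=\int_0^\infty\!\omega_2(\eta\bar\varphi'-\eta'\bar\varphi),\quad I_3=\int_0^\infty\!\bar\omega(\eta\varphi_2'+2\eta'\varphi_2).
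\]

Let $\hat\sigma(s)=\int_0^\infty\sigma_0e^{-sy}\,dy$, so that $\int_0^\infty V_0e^{-sy}\,dy=\hat\sigma(s)/s$. Then
\[
I_1=4\theta\,\hat\sigma(2)-4q\,\hat\sigma(\mu)+\frac{22+10\sqrt3i}7\,\hat\sigma(2q),
\]
with
\[
\hat\sigma(2)=-\frac{5\sqrt3}{21},\qquad\hat\sigma(\mu)=\frac{-9\sqrt3+2i}{39},\qquad\hat\sigma(2q)=\frac{-50\sqrt3+27i}{247}.
\]
This gives $\re I_1=530\sqrt3/1729\approx0.5309$.

For the other two integrals, put
\[
Z(s)=\frac{2\sqrt3i}{s+4}+\frac4{s+\bar\mu},\qquad Z_2(s)=\frac{2\theta}{s+\mu}-Z(s),\qquad Z_3(s)=Z(s)-\sqrt3i .
\]
Integrating the exponentials, we obtain
\begin{align*}
I_2&=(-2\sqrt3+6i)Z_2(\mu)+2iRc_3Z_2(q_2),\\
I_3&=-iR\big(c_1Z_3(\mu)+c_2Z_3(2)+c_3Z_3(q_2)\big).
\end{align*}
Here $Z_2(\mu)=-(11+4\sqrt3i)/39$. The other values, each with an error below $10^{-4}$, are
\begin{align*}
Z_2(q_2)&\approx-0.30745-0.14044i,&Z_3(\mu)&\approx0.78205-1.26573i,\\
Z_3(2)&\approx0.71429-0.90726i,&Z_3(q_2)&\approx0.80189-1.34653i,\\
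c_2&\approx-0.30990-0.07143i,&c_3&\approx-0.30899-0.35714i .
\end{align*}
Hence $\re I_2\approx2.043-2.123=-0.080$ and $\re I_3\approx R(-0.2912+0.2301+0.1297)\approx0.475$, each with an error below $0.005$. It follows that $0.916<\re(I_1+I_2+I_3)<0.937$, and so $0.37<a<0.38$. This completes the proof of Lemma~\ref{layer}.\qed

\begin{thebibliography}{99}

\bibitem{AM} A.~Afendikov and A.~Mielke, \emph{Dynamical properties of spatially non-decaying 2D Navier--Stokes flows with Kolmogorov forcing in an infinite strip}, J. Math. Fluid Mech. 7 (2005), S51--S67.

\bibitem{BCPW} J.~Bedrossian, M.~Coti Zelati, S.~Punshon-Smith and F.~Weber, \emph{Sufficient conditions for dual cascade flux laws in the stochastic 2d Navier--Stokes equations}, Arch. Ration. Mech. Anal. 237 (2020), 103--145.

\bibitem{BP} J.~Bourgain and N.~Pavlovi\'c, \emph{Ill-posedness of the Navier--Stokes equations in a critical space in 3D}, J. Funct. Anal. 255 (2008), 2233--2247.

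\bibitem{CT} J.~M.~Combes and L.~Thomas, \emph{Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators}, Comm. Math. Phys. 34 (1973), 251--270.

\bibitem{CFM} P.~Constantin, C.~Foias and O.~P.~Manley, \emph{Effects of the forcing function spectrum on the energy spectrum in 2-D turbulence}, Phys. Fluids 6 (1994), 427--429.

\bibitem{Dr} P.~G.~Drazin, \emph{Discontinuous velocity profiles for the Orr--Sommerfeld equation}, J. Fluid Mech. 10 (1961), 571--583.

\bibitem{GS1} Th.~Gallay and S.~Slijep\v cevi\'c, \emph{Energy bounds for the two-dimensional Navier--Stokes equations in an infinite cylinder}, arXiv:1308.1544.

\bibitem{GS2} Th.~Gallay and S.~Slijep\v cevi\'c, \emph{Uniform boundedness and long-time asymptotics for the two-dimensional Navier--Stokes equations in an infinite cylinder}, arXiv:1402.6563.

\bibitem{GY} B.~Gallet and W.~R.~Young, \emph{A two-dimensional vortex condensate at high Reynolds number}, J. Fluid Mech. 715 (2013), 359--388.

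\bibitem{GMS} Y.~Giga, S.~Matsui and O.~Sawada, \emph{Global existence of two-dimensional Navier--Stokes flow with nondecaying initial velocity}, J. Math. Fluid Mech. 3 (2001), 302--315.

\bibitem{Kr} R.~H.~Kraichnan, \emph{Inertial ranges in two-dimensional turbulence}, Phys. Fluids 10 (1967), 1417--1423.

\bibitem{MS} L.~D.~Meshalkin and Ya.~G.~Sinai, \emph{Investigation of the stability of a stationary solution of a system of equations for the plane movement of an incompressible viscous liquid}, J. Appl. Math. Mech. 25 (1961), 1700--1705.

\bibitem{MZ} A.~Mielke and S.~Zelik, \emph{Multi-pulse evolution and space-time chaos in dissipative systems}, Mem. Amer. Math. Soc. 198 (2009), no.~925.

\bibitem{Ng} T.~T.~Nguyen, \emph{Inverse energy transfer for 2D Navier--Stokes near a self-similar vortex collapse}, arXiv:2611.18269.

\bibitem{Pa} S.~Palasek, \emph{Arbitrary norm growth in the 3D Navier--Stokes equations}, arXiv preprint (2025).

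\bibitem{Si} G.~I.~Sivashinsky, \emph{Weak turbulence in periodic flows}, Physica D 17 (1985), 243--255.

\bibitem{St} J.~T.~Stuart, \emph{On the non-linear mechanics of wave disturbances in stable and unstable parallel flows. Part 1}, J. Fluid Mech. 9 (1960), 353--370.

\bibitem{SW} A.-S.~Sznitman and K.~Widmayer, \emph{An inviscid limit to an effective energy-enstrophy diffusion process}, arXiv:2602.15805.

\bibitem{TG} T.~Tatsumi and K.~Gotoh, \emph{The stability of free boundary layers between two uniform streams}, J. Fluid Mech. 7 (1960), 433--441.

\bibitem{TS} C.~V.~Tran and T.~G.~Shepherd, \emph{Constraints on the spectral distribution of energy and enstrophy dissipation in forced two-dimensional turbulence}, Physica D 165 (2002), 199--212.

\bibitem{TSC} C.~V.~Tran, T.~G.~Shepherd and H.-R.~Cho, \emph{Extensivity of two-dimensional turbulence}, Physica D 192 (2004), 187--195.

\bibitem{TY} Y.-K.~Tsang and W.~R.~Young, \emph{Forced-dissipative two-dimensional turbulence: a scaling regime controlled by drag}, Phys. Rev. E 79 (2009), 045308.

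\bibitem{Wa} T.~Wa\.zewski, \emph{Sur un principe topologique de l'examen de l'allure asymptotique des int\'egrales des \'equations diff\'erentielles ordinaires}, Ann. Soc. Polon. Math. 20 (1947), 279--313.

\end{thebibliography}

\end{document}
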